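\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hd}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\smi}{\smallsetminus}
\newcommand{\oli}{\overline}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Link}{Link}
\DeclareMathOperator{\wind}{wind}

\begin{document}
\title{Extension and boundary problems for positive currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed positive current of bidimension $(p,p)$ extends across a $C^2$ submanifold of real dimension $2p-1$ once its analytic components are removed. For currents of finite mass the submanifold may be any closed set having tangent planes almost everywhere. It follows that a $C^1$ cycle in an arbitrary complex manifold bounds a positive holomorphic chain as soon as it bounds a positive current. This gives a necessary and sufficient condition for the boundary problem, with no assumption of convexity or real analyticity. We also show that the linking number criterion in projective space fails for $C^\infty$ cycles of every odd dimension.
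\end{abstract}
\maketitle

\section{Introduction.}\noindent
Let $X$ be a complex manifold of dimension $n$, $M\subset X$ a closed set and $T$ a closed positive current of bidimension $(p,p)$, $p\ge1$, on $X\smi M$. Positivity of currents is meant in the weak sense of Lelong. By Siu's theorem \cite{Si} there is a unique decomposition
\begin{equation}\label{siu}
T=\sum_j c_j[V_j]+R .
\end{equation}
Here $c_j>0$, the {\it components} $V_j$ are distinct irreducible $p$-dimensional analytic subsets of $X\smi M$, and the {\it residual part} $R$ is a closed positive current whose Lelong numbers vanish outside a countable union of analytic sets of dimension less than $p$. If $T$ has locally finite mass near $M$, we extend these currents to $X$ by zero. The boundary of $T$, defined by $\langle bT,\alpha\rangle=\langle T,d\alpha\rangle$, is then supported in $M$.

A {\it holomorphic $p$-chain} is a locally finite integer combination of $p$-dimensional analytic subsets of $X\smi M$ which has locally finite mass in $X$. It is {\it positive} if its coefficients are. By a {\it rectifiable} current we mean a locally rectifiable current with integer multiplicities. Such a current $\Gamma$ {\it bounds} a chain $V$ if $\Gamma=bV$, with $M=\supp\Gamma$.

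We call $M$ {\it $m$-tangential} if, at $\Hd^m$-almost every point, its tangent cone (the cone of limits of secants) lies in a real $m$-plane. Such a set is countably $\Hd^m$-rectifiable. Examples are $m$-dimensional $C^1$ submanifolds, possibly with a closed singular set of measure zero, sets which are locally Lipschitz graphs over $\R^m$ and, for $m=1$, rectifiable curves. This is the class used by Dinh \cite{Di}, without the requirement of finite measure.

The extension problem for $T$ asks whether it is the restriction of a closed positive current on $X$. This is so if $\Hd^{2p-1}(M)=0$ (Harvey \cite{H}), or if $M$ is complete pluripolar and the mass is finite (Skoda and El Mir, see \cite{EM}). When $M$ has dimension $2p-1$ there is an obstruction, since $M$ may be the boundary of an analytic set.

The boundary problem asks which cycles are such boundaries. It contains the problem of extending an analytic set across the hole of a corona. Saracco and Tomassini \cite{ST} extend divisors from semi $1$-coronae by cohomological methods, and they show that curves need not extend. In higher codimension extension was obtained in \cite{DS} by solving a boundary problem (see also \cite{ST2}). In $\C^n$ the boundary problem was solved by Harvey and Lawson \cite{HL}, and for rectifiable cycles by Dinh \cite{Di}. For $\PP^n$ see \cite{DH}.

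Harvey and Lawson gave two criteria for a cycle to bound a positive chain in a manifold which is not Stein.
\begin{itemize}
\item[a)] In \cite{HL3} the integrals over $\Gamma$ of the forms $\alpha$ with $(d\alpha)^{p,p}+\omega^p\ge0$ are required to be bounded below, $\omega$ being a Hermitian form. Sufficiency is proved if each component of $\Gamma$ has a real analytic point or, more generally, a point where it can be pushed out along a piece of complex variety. That piece supplies the positive Lelong numbers to which Siu's theorem is applied.
\item[b)] In \cite{HL1}, \cite{HL2} the linking numbers of $\Gamma\subset\PP^n$ with algebraic varieties, divided by the degree, are required to be bounded below. Sufficiency is proved there for real analytic cycles, under a stability hypothesis on projective hulls. The model is the theorem of Alexander and Wermer \cite{AW2}, which holds for all smooth cycles in $\C^n$.
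\end{itemize}

We prove that analytic sets are the only obstruction to the extension problem in dimension $2p-1$. If $M$ is $(2p-1)$-tangential and $T$ has locally finite mass, then $R$ is closed on $X$. If moreover $bT$ is rectifiable, it is also the boundary of the positive chain $\sum\lfloor c_j\rfloor[V_j]$ (Theorem~\ref{main}). For a $C^2$ submanifold the hypothesis on the mass is automatic (Corollary~\ref{C2}). As an application, criterion a) holds for every rectifiable cycle with tangential support, compact or not, in every complex manifold (Theorem~\ref{plateau}). Criterion b), on the contrary, is false for $C^\infty$ cycles of any odd dimension (Theorem~\ref{counter}).

No piece of variety is given in advance, so the Lelong numbers have to be produced from the boundary. We do this by comparing the slices of $T$ with an extremal function which is positive at only countably many points of each fibre (Lemmas~\ref{sum} and~\ref{key}). The tangent planes are essential to this argument, and we do not treat arbitrary closed sets of finite $\Hd^{2p-1}$ measure.

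\section{Slices and extension of positive currents.}\noindent
The results of 2.1 and 2.2 are local. In their proofs $X$ is an open subset of $\C^n$ and, replacing $X$ by $X\times\C$, we assume $n>p$. We write $\beta$ for the Euclidean K\"ahler form, $\|T\|$ for the trace measure of $T$ and $dv$ for Euclidean volume forms.

Let $T$ be as in (\ref{siu}), with locally finite mass near $M$. Locally $T$ is the limit in mass of normal currents $\chi T$, where $\chi$ is smooth and vanishes near $M$. So $T$ is locally flat and can be sliced \cite[4.3]{F}. If $\lambda:\C^n\to\C^r$ is linear and onto, $r\le p$, then for almost every $t$ the slice $T_t$ is a positive current of bidimension $(p-r,p-r)$ in $\lambda^{-1}(t)$, with locally finite mass and no mass on $M$. We have
\begin{equation}\label{slice}
\langle T,\alpha\wedge\lambda^*dv\rangle=\int\langle T_t,\alpha\rangle\,dv(t),
\end{equation}
and $b(T_t)=(bT)_t$ if $r<p$. For $r=p$ the slices are positive measures. We then denote the projection by $\pi$ and the slices by $\nu_z$, and we put $g_\psi(z)=\int\psi\,d\nu_z$.

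The first lemma adapts the argument by which Ambrosio and Kirchheim deduce rectifiability from atoms of slices \cite[Section 7]{AK}.

\begin{lemma}\label{atoms}
For almost every $z\in\C^p$ the slice of $R$ has no atoms, and the slices of the currents $[V_j]$ are the counting measures of disjoint sets.
\end{lemma}

\begin{proof}
The second assertion follows from Sard's theorem, since the singular sets and the mutual intersections of the $V_j$ have null projections.

For the first we take $T=R$ and work in a product of balls $D\times B\Subset X\smi M$, with $\pi(z,w)=z$. Let $\mu$ be the projection of $\|R\|_{|D\times B}$. Almost every $z_0\in D$ has the following two properties. There is a constant $L$ with $\mu(B(z_0,r))\le Lr^{2p}$ for small $r$. For every $\psi\in C_c^\infty(B)$ the mean $m_r$ of $g_\psi$ on $B(z_0,r)$ tends to $\int\psi\,d\nu_{z_0}$ as $r\to0$.

Since $R$ is closed, $|\nabla g_\psi|\le C\|\nabla\psi\|_\infty\,\mu$ as measures. The Poincar\'e inequality gives $|m_r-m_{r/2}|\le CLr\|\nabla\psi\|_\infty$, and by summation
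$$
\Big|m_r-\int\psi\,d\nu_{z_0}\Big|\le 2CLr\|\nabla\psi\|_\infty .
$$
Suppose that $\nu_{z_0}$ has an atom of mass $\theta>0$ at $w_0$. Take $0\le\psi\le1$ supported in $B(w_0,Kr)$, with $\psi(w_0)=1$ and $|\nabla\psi|\le2/(Kr)$. If $K$ is a large constant, then $m_r\ge\theta/2$ for all small $r$. Hence $R$ has positive Lelong number at $(z_0,w_0)$. The set of such points has null projection.
\end{proof}

\subsection{Currents of bidimension $(1,1)$}
We use coordinates $(z,w)\in\C\times\C^{n-1}$, with $z=x+iy$ and $\pi(z,w)=z$.

Let $\Omega\subset\C$ be a bounded Lipschitz Jordan domain, $B$ the unit ball of $\C^{n-1}$ and $Q=\oli\Omega\times\oli B$. Let $E\subset b\Omega\times B$ be a compact set on which $\pi$ is injective, and $\varpi(z)$ the harmonic measure of $\pi(E)$ at $z\in\Omega$. Denote by $\F$ the family of the functions $\varphi$, continuous and plurisubharmonic near $Q$, such that $\varphi<0$ on $Q$ and $\varphi<-1$ on $E$. This family is stable under maxima. The function
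$$
h=\inf_{\varphi\in\F}(-\varphi)
$$
is upper semicontinuous on $Q$, and $0\le h\le1$.

The proof of the next lemma is a weighted form of the classical subharmonicity of the $N$-th diameter of the fibres of a hull, due to Wermer, Senichkin and S\l odkowski (see \cite[Chapter 11]{AW1}).

\begin{lemma}\label{sum}
For every $z\in\Omega$ we have $\sum_{w\in\oli B}h(z,w)\le\varpi(z)$.
\end{lemma}

\begin{proof}
{\it Step 1: $h=0$ on $bQ\smi E$.} On $\{|w|=1\}$ use $\varphi=C(|w|^2-1)-\e$. Now let $\zeta\in b\Omega$ and $(\zeta,w_0)\in Q\smi E$. Let $w_1$ be the point with $(\zeta,w_1)\in E$ if there is one, and any point of $B\smi\{w_0\}$ otherwise. There are points $\zeta'\notin\oli\Omega$ arbitrarily close to $\zeta$ with $\delta={\rm dist}(\zeta',\oli\Omega)\ge c|\zeta-\zeta'|$, where $c>0$ is fixed. The function
$$
\varphi=\max\Big(-2,\ \e\log\frac{\delta\,|w-w_1|}{3\,|z-\zeta'|}\Big)
$$
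is negative on $Q$, and less than $-1$ where $|w-w_1|<e^{-1/\e}$. The remaining points of $E$ form a compact set whose projection misses $\zeta$. Therefore $\varphi\in\F$ if $\zeta'$ is close to $\zeta$. Since $\varphi(\zeta,w_0)\ge\e\log(c|w_0-w_1|/3)$ and $\e$ is arbitrary, $h(\zeta,w_0)=0$.

{\it Step 2: let $D\Subset\Omega$ be a disc and $u$ plurisubharmonic near $\oli D\times\oli B$. If $h+u<0$ on $bD\times\oli B$, then $h+u\le0$ on $D\times\oli B$.} As $h\ge0$, the maximum principle gives $u<0$ on $\oli D\times\oli B$. By Step 1, $h+u<0$ on the whole boundary of $D\times B$. Both inequalities survive regularization, so we may take $u$ continuous. By compactness there is $\varphi\in\F$ with $\varphi>u$ on that boundary. The function equal to $\max(\varphi,u)$ on $D\times B$ and to $\varphi$ elsewhere belongs to $\F$. Hence $u\le-h$.

{\it Step 3: if $u(z,w,t)$ is plurisubharmonic on $\Omega\times\C^{n-1}\times\C^l$, then}
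$$
\tilde u(z,t)=\max_{w\in\oli B}\,\big(h(z,w)+u(z,w,t)\big)
$$
{\it is plurisubharmonic on $\Omega\times\C^l$.} It is upper semicontinuous. On a complex line where $z$ is constant it is a supremum of subharmonic functions. Any other line has the form $t=t(z)$. If $P$ is a polynomial and $\tilde u(z,t(z))<{\rm Re}\,P(z)$ on $bD$, then Step 2 applied to $u(z,w,t(z))-{\rm Re}\,P(z)$ gives $\tilde u(z,t(z))\le{\rm Re}\,P(z)$ on $D$.

Applying Step 3 $N$ times, we find that
$$
s(z)=\max_{w_1,\dots,w_N\in\oli B}\Big(\sum_i h(z,w_i)+\e\sum_{i<j}\log\frac{|w_i-w_j|}2\Big)
$$
is subharmonic on $\Omega$. It is upper semicontinuous on $\oli\Omega$. Only distinct points $w_i$ contribute, and each fibre contains at most one point of $E$. So Step 1 gives $s\le1$ on $\pi(E)$ and $s\le0$ on the rest of $b\Omega$. Thus $s\le\varpi$. Now fix distinct points $w_1,\dots,w_N$ and let $\e\to0$.
\end{proof}

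From now on in this subsection $M$ is $1$-tangential, and $T$ has bidimension $(1,1)$ and locally finite mass near $M$. We express $bT$ in terms of the slices $\nu_z$.

For $L\in\mathbb N$ let $M^L$ be the closed set of the points $a\in M$ such that
\begin{equation}\label{cone}
|a'-a|\le L\,|x(a')-x(a)|\qquad\hbox{for all }a'\in M\hbox{ with }|a'-a|<1/L .
\end{equation}
Small pieces of $M^L$ are Lipschitz graphs over subsets of the $x$-axis. A point whose tangent cone lies in a line transverse to $\{dx=0\}$ belongs to some $M^L$. By the area formula, the other points of $M$ have null image under $x$. So, for almost every $x$, the closed set $M_x=M\cap\{{\rm Re}\,z=x\}$ is contained in $\bigcup_LM^L$. In particular it is locally finite.

For $\psi\in C_c^\infty(X)$ consider the measures
$$
\sigma_\psi=\pi_*(T\wedge d\psi\wedge dx),\qquad \sigma'_\psi=\pi_*(T\wedge d\psi\wedge dy).
$$
Since $T$ is positive, the Cauchy--Schwarz inequality gives, for Borel sets $A\subset\C$,
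\begin{equation}\label{CS}
(|\sigma_\psi|+|\sigma'_\psi|)(A)\le C\Big(\int_Ag_{|\nabla\psi|^2}\,dv\Big)^{1/2}\,\|T\|\big(\pi^{-1}(A)\cap\supp\psi\big)^{1/2}.
\end{equation}
Hence $\sigma_\psi$ and $\sigma'_\psi$ are integrable functions. Testing $T$ on $d(\eta\psi\,dx)$ and $d(\eta\psi\,dy)$, with $\eta=\eta(z)$, we get
\begin{equation}\label{grad}
\partial_yg_\psi=-\sigma_\psi,\quad\partial_xg_\psi=\sigma'_\psi\qquad\hbox{outside }\pi(M\cap\supp\psi).
\end{equation}
Therefore, for almost every $x$, the function $y\mapsto g_\psi(x+iy)$ is, up to a null set, absolutely continuous apart from finitely many jumps. The sum of its jumps is $\int\sigma_\psi(x+iy)\,dy$.

Apply this to countable families of functions $\psi$ which are dense in $C_c(X)$ and in $C_c(X\smi M)$. For almost every $x$ and every $y$, the positive measures $\nu_{x+iy'}$ then have essential weak limits $\nu^+_{x+iy}$ as $y'\downarrow y$ and $\nu^-_{x+iy}$ as $y'\uparrow y$, and these limits agree outside $M$. We define the {\it traces} of $T$ at $a\in M_x$ by
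$$
\theta^\pm(a)=\nu^\pm_{\pi(a)}(\{a\}).
$$
They are nonnegative and additive in $T$, and on each graph contained in $M^L$ they are measurable functions of $x$. Since $\langle bT,\psi\,dx\rangle=\int\sigma_\psi\,dv$, we have
\begin{equation}\label{jump}
\langle bT,\psi\,dx\rangle=\int_\R\ \sum_{a\in M_x}\psi(a)\big(\theta^+(a)-\theta^-(a)\big)\,dx .
\end{equation}

\begin{lemma}\label{key}
Let $c\ge0$, and assume that $c_j\le c$ for all the components of $T$. Then $\theta^\pm\le c$ on $M_x$ for almost every $x$.
\end{lemma}

\begin{proof}
Changing $z$ into $-z$ exchanges the two traces, so we consider $\theta^+$. If the statement is false, there are $c'>c$, an integer $L$ and a compact set $E\subset M^L$ such that $x(E)$ has positive length and $\theta^+\ge c'$ on $E$. Shrink $E$, translate and dilate. We may then assume that $E\subset\{|a|\le1/2\}$, that $X$ contains the box $\{|x|\le1,\ |y|\le3L\}\times\oli B$, and that the inequality in (\ref{cone}) holds for $a\in E$ and for every $a'\in M$ in this box. Put
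$$
\ell(x)=\min_{a\in E}\big(y(a)+L|x-x(a)|\big),\qquad \Omega=\{|x|<1,\ \ell(x)<y<3L\}.
$$
By (\ref{cone}), $\pi$ is injective on $E$, $\pi(E)$ lies in the graph of $\ell$, and $M$ does not meet $\Omega\times\oli B$. We are in the situation of Lemma~\ref{sum}. By the theorem of F. and M. Riesz, length and harmonic measure on $b\Omega$ have the same null sets, so $\varpi>0$. Let $\mu$ be the projection of $\|T\|_{|\Omega\times\oli B}$. It is a finite measure. Let $G\mu$ be its Green potential in $\Omega$, with $\Delta G\mu=-\mu$.

Fix a smooth convex function $F$ on $\R$ with $F=0$ on $(-\infty,0]$ and $F'=1$ on $[1,\infty)$. For a smooth $\varphi\in\F$ put
$$
\psi=F(3-4|w|^2)-F(3-4|w|^2+\varphi).
$$
Near $Q$ we have $0\le\psi\le-\varphi$. Moreover $\psi=0$ for $|w|^2\ge3/4$, $\psi\ge1$ on $E$, and $dd^c\psi\le C\beta$. Here and below $C$ does not depend on $\varphi$. After multiplication by a cut-off function of $z$ equal to $1$ near $\oli\Omega$, $\psi$ is a nonnegative element of $C_c^\infty(X)$. We study
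$$
u=\min(g_\psi,c')\quad\hbox{on }\Omega .
$$

Since $T$ is closed on $\Omega\times B$, we have $\langle T,\psi\,dd^c\eta\rangle=\langle T,\eta\,dd^c\psi\rangle$ for $\eta\in C_c^\infty(\Omega)$. Thus $\Delta g_\psi\le C\mu$. So $u+CG\mu$ is the minimum of two superharmonic functions, and $\Delta u\le C\mu$.

Being smooth and nonnegative, $\psi$ satisfies $|\nabla\psi|^2\le K\psi$ for some $K$ depending on $\varphi$. Differentiating (\ref{CS}) and using (\ref{grad}), we get $|\nabla g_\psi|^2\le CK\,g_\psi\,d\mu/dv$ almost everywhere on $\Omega$. Hence $u\in W^{1,2}(\Omega)$. Its boundary values on the graph of $\ell$ are its limits along vertical lines. They are equal to $c'$ almost everywhere on $\pi(E)$, because $\int\psi\,d\nu^+_{\pi(a)}\ge\theta^+(a)\ge c'$ for $a\in E$. The Poisson integral $H$ of the boundary values of $u$ therefore satisfies $H\ge c'\varpi$.

Let $0\le\eta\in C_c^\infty(\Omega)$ and $\xi=G\eta$. Then
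$$
\int(H-u)\,\eta\,dv=-\int\nabla u\cdot\nabla\xi\,dv\le C\int\xi\,d\mu=C\int\eta\,G\mu\,dv .
$$
The first equality is Green's formula. It passes from smooth functions on $\oli\Omega$ to $u$ by a bounded approximation in $W^{1,2}$ whose boundary values converge almost everywhere. The inequality is obtained by testing $\Delta u\le C\mu$ on $(\xi-\e)^+$ and letting $\e\to0$. It follows that, for almost every $z\in\Omega$,
$$
\int_{\oli B}(-\varphi)\,d\nu_z\ \ge\ u(z)\ \ge\ c'\varpi(z)-CG\mu(z).
$$

By Lindel\"of's theorem and regularization, $-h$ is the pointwise limit on $Q$ of a uniformly bounded sequence of smooth elements of $\F$. So the last inequality holds with $h$ in place of $-\varphi$. By Lemma~\ref{sum}, $h(z,\cdot)$ vanishes outside a countable set. By Lemma~\ref{atoms}, the atoms of $\nu_z$ have mass at most $c$. Hence, almost everywhere,
$$
c'\varpi(z)-CG\mu(z)\le\int_{\oli B}h\,d\nu_z\le c\sum_wh(z,w)\le c\,\varpi(z).
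$$
Thus the Green potential $CG\mu$ has the positive harmonic minorant $(c'-c)\varpi$, which is impossible.
\end{proof}

\begin{theorem}\label{curves}
Let $M$ be $1$-tangential, and let $T$ be a closed positive current of bidimension $(1,1)$ on $X\smi M$, with locally finite mass near $M$. Then $bR=0$. If $bT$ is rectifiable, then $bT=bV$, where $V=\sum\lfloor c_j\rfloor[V_j]$.
\end{theorem}

\begin{proof}
By Lemma~\ref{key} with $c=0$ the traces of $R$ vanish. So (\ref{jump}) gives $\langle bR,\psi\,dx\rangle=0$. Every nonzero real linear function is the real part of a complex coordinate. Hence $bR=0$.

Let $\theta_j^\pm$ be the traces of $[V_j]$. They are nonnegative integers, since they are masses of atoms of limits of counting measures. Lemma~\ref{key}, applied to $[V_1]+\dots+[V_N]$, gives $\sum_j\theta^\pm_j\le1$. So at each point at most one $\theta_j^+$ and at most one $\theta_j^-$ is nonzero.

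The mass of $T_N=\sum_{j>N}c_j[V_j]$ tends to zero locally. The corresponding functions $g_\psi$ and $\sigma_\psi$ tend to zero in $L^1(\C)$. Along a subsequence they do so in $L^1$ of almost every vertical line. The possible jumps on such a line lie in a finite set independent of $N$, so by (\ref{grad}) the one-sided limits of $g_\psi$ tend to zero. Thus the traces of $T_N$ decrease to zero, and
$$
\theta^\pm=\sum_jc_j\theta^\pm_j,\qquad \theta^\pm_V=\sum_j\lfloor c_j\rfloor\theta_j^\pm=\lfloor\theta^\pm\rfloor ,
$$
where $\theta^\pm_V$ are the traces of $V$.

Formula (\ref{jump}) says that the slices of $bT$ by the function $x$ are the measures $\sum_a(\theta^+(a)-\theta^-(a))\delta_a$. If $bT$ is rectifiable, $\theta^+-\theta^-$ is therefore an integer. It is then equal to $\lfloor\theta^+\rfloor-\lfloor\theta^-\rfloor$. By (\ref{jump}), $\langle bV,\psi\,dx\rangle=\langle bT,\psi\,dx\rangle$, and we conclude as before.
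\end{proof}

\subsection{Currents of bidimension $(p,p)$}
The general case follows from Theorem~\ref{curves} by slicing.

\begin{theorem}\label{main}
Let $X$ be a complex manifold and $M\subset X$ a closed $(2p-1)$-tangential set. Let $T=\sum c_j[V_j]+R$ be a closed positive current of bidimension $(p,p)$ on $X\smi M$, with locally finite mass near $M$.
\begin{itemize}
\item[a)] The residual part $R$ is closed on $X$.
\item[b)] If $bT$ is rectifiable, then $V=\sum\lfloor c_j\rfloor[V_j]$ is a positive holomorphic chain with $bV=bT$, and $T-V$ is a closed positive current on $X$.
\end{itemize}
\end{theorem}

\begin{proof}
The components with $c_j\ge1$ form a locally finite family in $X\smi M$, so $V$ is a holomorphic chain. Assume $p\ge2$ and let $\lambda:\C^n\to\C^{p-1}$ be linear and onto. We check that Theorem~\ref{curves} applies to almost every slice.

By Eilenberg's inequality and the coarea formula \cite[2.10.25, 3.2.22]{F}, for almost every $t$ the following holds at $\Hd^1$-almost every point $a\in M\cap\lambda^{-1}(t)$: the tangent cone of $M$ lies in a $(2p-1)$-plane $P_a$ which $\lambda$ maps onto $\C^{p-1}$. The tangent cone of $M\cap\lambda^{-1}(t)$ at $a$ then lies in the line $P_a\cap\ker\lambda$. So $M\cap\lambda^{-1}(t)$ is $1$-tangential.

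For almost every $t$ we have $T_t=\sum c_j[V_j]_t+R_t$. By Sard's theorem the $[V_j]_t$ are reduced curves, possibly empty, without common components. The current $R_t$ has no component. Indeed, some coordinate $z_i$ would be nonconstant on it, and the slices of $R_t$ by $z_i$ would have atoms on a set of values of positive measure. For almost every $t$ this is excluded by Lemma~\ref{atoms}, applied to $\pi=(\lambda,z_i)$, and Fubini's theorem. So the decomposition (\ref{siu}) of $T_t$ is the slice of that of $T$. Finally, almost all slices of a rectifiable current are rectifiable.

Let $S=R$ in case a) and $S=T-V$ in case b). By Theorem~\ref{curves}, $bS_t=0$ for almost every $t$. By (\ref{slice}), $\langle bS,\alpha\wedge\lambda^*dv\rangle=0$ for all test $1$-forms $\alpha$. The forms $\lambda^*dv$ span the constant $(p-1,p-1)$-forms. Hence $bS$ vanishes on forms of type $(p,p-1)$ and $(p-1,p)$. It vanishes on the other types because $S$ has bidimension $(p,p)$.
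\end{proof}

For regular $M$ the mass can be estimated by an argument of Chern--Levine--Nirenberg type.

\begin{lemma}\label{mass}
If $M$ is a closed $C^2$ submanifold of dimension $2p-1$, every closed positive current $T$ of bidimension $(p,p)$ on $X\smi M$ has locally finite mass near $M$.
\end{lemma}

\begin{proof}
Let $0\in M$. A generic linear map $\lambda:\C^n\to\C^{p-1}$ is onto on $T_0M$, and $\beta^{p-1}$ is a linear combination of finitely many forms $\lambda^*dv$ with such $\lambda$. So it suffices to bound near $0$ the mass of $S=T\wedge\lambda^*dv$. This current acts only on the restrictions of forms to the fibres of $\lambda$.

Choose linear coordinates $(t,z,w)$ with $t=\lambda$, in which $M$ is a $C^2$ graph $(y,w)=\eta(t,x)$. Put $s=(y,w)-\eta(t,x)$. On a fibre of $\lambda$ the kernel of $ds$ is a real line, so the Hermitian form $|ds(\xi)|^2+|ds(i\xi)|^2$ is positive definite there. For small $r>0$ consider
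$$
u=\sqrt{|s|^2+r^2}+C|s|^2-(x-x_0)^2-\tfrac65r .
$$
As a function of $s$, the first term is convex, has gradient of norm at most $1$, and has Hessian at least $c/r$ for $|s|\le2r$. Take $C$ large. In a fixed neighbourhood of $0$, the function $u$ is then plurisubharmonic on the fibres, with Levi form at least $c'/r$ where $|s|\le2r$. Moreover $u<0$ on $M$, and $u>0$ on
$$
A=\{r\le|s|\le2r,\ (x-x_0)^2\le r/10\}.
$$

Let $\chi=\chi_1(t)\chi_2(z,w)\ge0$ be a cut-off function supported in that neighbourhood, with both factors equal to $1$ near $0$. Take the support of $\chi_1$ so small that $x$ does not vanish on $M\cap\Sigma$, where $\Sigma=\supp\chi_1\times\supp d\chi_2$. We have $u\le|s|+C|s|^2-(x-x_0)^2$. So, for small $|x_0|$, $u^+$ vanishes on a neighbourhood of $M\cap\Sigma$ independent of $r$ and $x_0$. Approximating $u^+$ by smooth convex functions of $u$ and integrating by parts, we obtain
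$$
\frac1r\int_A\chi\,d\|S\|\le C'\langle S,u^+dd^c\chi\rangle\le C'' ,
$$
with constants independent of $r$ and $x_0$. Near $0$ the set $\{r\le|s|\le2r\}$ is covered by $O(r^{-1/2})$ sets $A$, so it has mass $O(r^{1/2})$. Now sum over $r=2^{-k}$.
\end{proof}

\begin{corollary}\label{C2}
Let $M$ be a closed $C^2$ submanifold of dimension $2p-1$. The residual part of any closed positive current of bidimension $(p,p)$ on $X\smi M$ extends to a closed positive current on $X$.
\end{corollary}

A condition on the Hausdorff dimension of $M$ would not suffice. Let $K\subset\C$ be a Cantor set of box dimension zero, with a nonatomic probability measure. The average over $w\in K$ of the currents $[\{y>0\}\times\C^{p-1}\times\{w\}]$ has no components. Its boundary is nonzero and is supported in a set of dimension $2p-1$.

\subsection{Consequences for the boundary problem.}
Let $X$ be any complex manifold, with a Hermitian form $\omega$. In the next statement the equivalence of ii) and iii) is the duality argument of \cite{HL3}. The new part is that they imply i).

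\begin{theorem}\label{plateau}
Let $\Gamma$ be a rectifiable current of dimension $2p-1$ in $X$ whose support is $(2p-1)$-tangential, for instance a closed oriented $C^1$ submanifold. For $\Lambda>0$ the following are equivalent:
\begin{itemize}
\item[i)] $\Gamma$ bounds a positive holomorphic $p$-chain $V$ with $\langle V,\omega^p\rangle\le\Lambda$;
\item[ii)] $\Gamma=bT$ for a positive current $T$ of bidimension $(p,p)$ with $\langle T,\omega^p\rangle\le\Lambda$;
\item[iii)] $\langle\Gamma,\alpha\rangle\ge-\Lambda$ for every smooth real $(2p-1)$-form $\alpha$ with compact support such that $(d\alpha)^{p,p}+\omega^p$ is strongly positive.
\end{itemize}
\end{theorem}

\begin{proof}
If i) holds, then $\langle\Gamma,\alpha\rangle=\langle V,d\alpha+\omega^p\rangle-\langle V,\omega^p\rangle\ge-\Lambda$, which is iii).

Assume that ii) fails. The positive currents $T$ with $\langle T,\omega^p\rangle\le\Lambda$ form a weakly compact convex set containing $0$, and so do their boundaries. By the Hahn--Banach theorem there is a test form $\alpha$ with $\langle\Gamma,\alpha\rangle<-\Lambda\le\langle T,d\alpha\rangle$ for all such $T$. Taking $T$ supported at one point, we see that $(d\alpha)^{p,p}+\omega^p$ is strongly positive. So iii) fails.

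Assume ii). The current $T$ is locally normal and $\Hd^{2p}(\supp\Gamma)=0$, so $T$ has no mass on $\supp\Gamma$ \cite[4.1.20, 4.1.21]{F}. Theorem~\ref{main} gives a positive chain $V\le T$ with $bV=\Gamma$.
\end{proof}

Any positive chain has finite mass for a suitable $\omega$. So Theorem~\ref{plateau} characterizes the boundaries of positive chains also when $\Gamma$ is not compact, as happens in a semi $q$-corona. For connected cycles in compact manifolds it covers all chains.

\begin{corollary}
Let $X$ be compact and $M\subset X$ a compact connected oriented $C^1$ submanifold of dimension $2p-1$. Then $M$ bounds a holomorphic chain if and only if one of the currents $\pm[M]$ satisfies {\rm iii)} for some $\Lambda$.
\end{corollary}

\begin{proof}
The condition is sufficient by Theorem~\ref{plateau}. If $M$ bounds a chain, some component $V_j$ has nonzero boundary. By the constancy theorem \cite[4.1.31]{F}, $b[V_j]=m[M]$ with $m\ne0$. Then $[V_j]/|m|$ satisfies ii) for one of the two signs.
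\end{proof}

\section{Linking numbers of smooth cycles in projective space.}\noindent
Let $\omega$ be the Fubini--Study form of $\PP^n$, normalized so that a line has area $1$. Let $M$ be a compact oriented submanifold of dimension $2p-1$ and $Z\subset\PP^n\smi M$ an algebraic variety of codimension $p$. Their linking number \cite{HL1} is
$$
\Link(M,Z)=N\cdot Z-\deg Z\int_N\omega^p ,
$$
where $N$ is any integral chain with $bN=M$. If $M$ bounds a positive holomorphic chain, the quotients $\Link(M,Z)/\deg Z$ are bounded below. For $p=1$ such a bound is equivalent to condition iii) of Theorem~\ref{plateau} restricted to the forms $\alpha=d^cu$ \cite[Proposition 5.2]{HL1}. We show that this restriction loses information. The example is a lacunary series, in the spirit of the smooth nonpluripolar curve of Diederich and Forn\ae ss \cite{DF}.

\medskip
\noindent{\bf Example.} Put $k_j=2^{j^2}$ and $\delta_j=2^{-j^3}$. For $0<\tau\le1$ let
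\begin{equation}\label{f}
f(z)=\sum_{j\ge1}\delta_jz^{k_j}+\tau\sum_{j\ge1}\delta_{j+2}\,z^{-j}.
\end{equation}
This function is holomorphic for $0<|z|<1$ and $C^\infty$ up to the unit circle. It has an essential singularity at $0$. By Hadamard's gap theorem it cannot be continued across any arc of the circle. Let $\Gamma\subset\C^2\subset\PP^2$ be the graph of $f$ over the positively oriented unit circle.

\medskip
We write $\mathbf M$ for the mean over $|z|=1$, or over $|z|=|\zeta|=1$ when both variables occur.

\begin{lemma}\label{torus}
Let $Q(z,\zeta)\not\equiv0$ be a polynomial of degree at most $d$ in $\zeta$ and at most $\e kd$ in $z$, where $k,d\in\mathbb N$ and $0<\e\le1$. Then, for $0<\eta\le1/2$,
$$
\mathbf M\log|Q(z,z^k+\eta\zeta)|\ \ge\ \mathbf M\log|Q(z,\zeta)|-18\,d\sqrt\e\,\log_2(1/\eta).
$$
\end{lemma}

\begin{proof}
The function $v(t)=d^{-1}\mathbf M\log|Q(z,tz^k)|$ is subharmonic on $\C$. Its means on the circles $|t|=r$ and $|t-1|=\rho$ are
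$$
J(r)=d^{-1}\mathbf M\log|Q(z,r\zeta)|,\qquad m(\rho)=d^{-1}\mathbf M\log|Q(z,z^k+\rho\zeta)| .
$$
They are increasing convex functions of $\log r$ and $\log\rho$, and the slope of $J$ is at most $1$. For $|\zeta|=1$ and $a\in\C$,
$$
\frac1k\sum_{z^k=\zeta}\log|z-a|=\frac1k\log|\zeta-a^k|\le\mathbf M\log|z-a|+\frac1k .
$$
Apply this to the roots of $Q(\cdot,t\zeta)$ and average over $\zeta$. We get $v(t)\le J(|t|)+\e$.

Let $\rho=\sqrt\e/2$. The nonnegative function $J(|t|)+\e-v(t)$ has mean $\e$ on every circle centred at $0$. Its mean on the disc $|t-1|<\rho$ is therefore at most $4\e/\rho$. Since $J(|t|)$ is subharmonic, its mean on that disc is at least $J(1)$. Hence
$$
m(\rho)\ge J(1)-8\sqrt\e,\qquad m(2\rho)\le J(1+2\rho)+\e\le J(1)+2\sqrt\e .
$$
If $\eta\ge\rho$, then $m(\eta)\ge m(\rho)$. If $\eta<\rho$, convexity gives $m(\eta)\ge m(\rho)-10\sqrt\e\log_2(\rho/\eta)$. The lemma follows in both cases.
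\end{proof}

\begin{lemma}\label{wind}
Given $\e>0$, if $\tau$ is small enough, every polynomial $P(z,w)$ without zeros on $\Gamma$ has winding number $\wind(P,\Gamma)\ge-\e\deg P$.
\end{lemma}

\begin{proof}
Let $d=\deg P\ge1$ and $u=d^{-1}\log|P|$. Let $f_j$ be the sum of the first $j$ terms of both series in (\ref{f}), with $f_0=0$, and put
$$
I_j=\mathbf M\,u\big(z,f_j(z)+\delta_{j+1}\zeta\big).
$$
The polynomial $Q=z^{(j-1)d}P(z,f_{j-1}(z)+\delta_j\zeta)$ has degree at most $2k_{j-1}d=4^{1-j}k_jd$ in $z$. Lemma~\ref{torus}, with $k=k_j$ and $\eta=\delta_{j+1}/\delta_j$, gives
$$
\mathbf M\,u\big(z,f_{j-1}(z)+\delta_jz^{k_j}+\delta_{j+1}\zeta\big)\ge I_{j-1}-Cj^22^{-j}.
$$
The mean of $\log|a+\delta\zeta|$ over $|\zeta|=1$ is $\log\max(|a|,\delta)$, a $(1/\delta)$-Lipschitz function of $a$. Factoring $P$ in $w$, we see that adding the term $\tau\delta_{j+2}z^{-j}$ changes the left hand side by at most $\delta_{j+2}/\delta_{j+1}\le2^{-j}$. Thus $I_j\ge I_{j-1}-(C+1)j^22^{-j}$.

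Since $u$ is continuous near $\Gamma$, $I_j$ tends to $\mathbf M\,u(z,f(z))$. By Mahler's inequality \cite{Ma}, the sum of the moduli of the coefficients of $P(z,\zeta/2)$ is at most $4^de^{dI_0}$. So $u\le I_0+\log8$ on the unit bidisc. Consequently
\begin{equation}\label{mahler}
\mathbf M\,u(z,f(z))\ \ge\ \max_{|z|,|w|\le1}u-C_0 ,
\end{equation}
where $C_0$ depends neither on $P$ nor on $\tau$.

Choose $r<1$ with $C_0\le\e\log(1/r)$, and then $\tau$ so small that $|f|\le1$ on $|z|=r$. The mean of $u(z,f(z))$ over $|z|=e^s$ is a convex function of $s\le0$. Its slope at $s=0$ is $\wind(P,\Gamma)/d$. By (\ref{mahler}) its increment between $\log r$ and $0$ is at least $-C_0$. Hence that slope is at least $-\e$.
\end{proof}

For $p\ge1$ consider the Segre variety $Y=\PP^2\times\PP^{p-1}\subset\PP^{3p-1}$ and its $C^\infty$ submanifold $M=\Gamma\times\PP^{p-1}$.

\begin{lemma}\label{nobound}
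$M$ bounds no holomorphic $p$-chain in $\PP^{3p-1}$.
\end{lemma}

\begin{proof}
Suppose that $bV=[M]$. Let $A$ be the graph of $f$ over $0<|z|<1$, and let $L\subset\PP^2$ be the closure of the line $z=0$. Outside $L\times\PP^{p-1}$ the current $W=V-[A\times\PP^{p-1}]$ is closed, rectifiable and of bidimension $(p,p)$, and its support has zero $\Hd^{2p+1}$ measure. By the theorem of Harvey and Shiffman \cite{HS}, it is a holomorphic chain there.

The connected manifold $A\times\PP^{p-1}$ is contained in the support of $V$ or in that of $W$. Intersect with $\PP^2\times\{t\}$, for $t$ generic. We find that $A$ is contained in an analytic curve of $\PP^2\smi\Gamma$ or in an analytic curve of $\PP^2\smi L$.

In the first case, by Picard's theorem, the curve has a nonisolated intersection at $(0,c)$ with the line $w=c$ for all $c$ but at most one. It would then contain a piece of each of these lines, which is absurd. In the second case the curve contains $\Gamma$. Near all but finitely many points of $\Gamma$ it is the graph of a holomorphic function of $z$. So $f$ continues across an arc of the unit circle, again a contradiction.
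\end{proof}

These lemmas give the result on criterion b).

\begin{theorem}\label{counter}
For every $p\ge1$ there is a compact connected oriented $C^\infty$ submanifold $M\subset\PP^{3p-1}$ of dimension $2p-1$ which bounds no holomorphic chain, although $\Link(M,Z)/\deg Z$ is bounded below as $Z$ ranges over the algebraic varieties of codimension $p$ disjoint from $M$.
\end{theorem}

\begin{proof}
Choose $\tau$ as in Lemma~\ref{wind} and take $M=\Gamma\times\PP^{p-1}$. By Lemma~\ref{nobound} only the linking numbers remain to be estimated. Let $N\subset\C^2$ be a chain with $bN=\Gamma$. After a small generic projective transformation, which does not change $\Link(M,Z)$, the variety $Z$ meets $Y$ in an effective $1$-cycle of degree $\deg Y\deg Z$. Its image $Z'$ in $\PP^2$ is an effective $1$-cycle of at most this degree, disjoint from $\Gamma$. If $P$ is an affine equation of $Z'$, then
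$$
(N\times\PP^{p-1})\cdot Z=N\cdot Z'=\wind(P,\Gamma)\ge-\e\deg Y\deg Z .
$$
Hence $\Link(M,Z)/\deg Z\ge-\e\deg Y-\int_{N\times\PP^{p-1}}\omega^p$.
\end{proof}

\end{document}
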